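\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsthm,enumerate}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\frakd}{{\mathfrak d}}
\newcommand{\frakp}{{\mathfrak p}}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Norm}{Norm}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\title{On Fermat Type Equations of Prime Power Exponent over Number Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the equations $x^N+y^N=z^N$ and $x^N+y^N=z^3$ over number fields of arbitrary signature, without assuming any conjecture. Our first result is that Fermat's Last Theorem for the exponent $N=2^n$ holds over every number field of degree at most $N/16$. Non-trivial solutions exist in degree at most $N-2$, so this is sharp up to the constant. Our second result concerns fields $K$ which contain $\Q(\zeta_3)$ and have a single prime $\lambda$ above $3$. For such a field, $x^N+y^N=z^3$ has no non-trivial primitive solution with $\lambda\mid y$ once $N=3^n\geq 15[K:\Q]$. The proofs combine Kummer's descent with the division of divisor classes on $\ell$-adic discs.
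\end{abstract}

\maketitle

\section{Introduction}

Over which number fields does Fermat's Last Theorem (FLT) remain true? One way to approach this question is to fix the field $K$ and let the exponent be a large prime. Freitas and Siksek \cite{FS} proved such an asymptotic FLT for many totally real fields by the modular method, and Freitas and Kraus \cite{FK} have recently reached almost all real quadratic fields. For general $K$, \c{S}eng\"un and Siksek \cite{SS} obtained similar results under two conjectures: Serre's modularity conjecture over $K$, and the existence of elliptic curves or fake elliptic curves attached to rational newforms. Under the same conjectures, Isik, Kara and Ozman \cite[Theorem 1.1]{IKO} treated $a^p+b^p=c^3$ over fields of narrow class number one which contain $\Q(\zeta_3)$ and have one prime $\lambda$ above $3$. They showed that for $p>B_K$ there is no non-trivial primitive solution with $\lambda\mid b$. In these theorems the bound on the exponent depends on the field, and the field has to satisfy arithmetic conditions.

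One expects that only the degree of the field should matter. Let $F_N$ be the Fermat curve $x^N+y^N=z^N$. Its lines through a rational point cut out infinitely many points of degree at most $N-1$. Debarre and Klassen \cite{DK} deduced from a theorem of Faltings that, for $N\geq 7$, there are only finitely many points of degree at most $N-2$. Their proof gives no way to find these points, and the problem of determining them is discussed in \cite{DK} and \cite{KT}. The known answers concern small exponents. Aigner \cite{Ai} and Faddeev \cite{Fa} treated the quartic. Gross and Rohrlich \cite{GR} found the points of degree at most $(p-1)/2$ on $F_p$ for $p=3,5,7,11$. The cases $p=5,7$ were taken further in \cite{KT} and \cite{Tz}. These results rest on the finiteness of a Mordell--Weil group, and by \cite{GR} the Jacobian of $F_p$ has positive rank for every prime $p>7$.

In this paper we determine the points of $F_N$, for infinitely many $N$, up to a degree proportional to $N$. As far as we know, this had not been done before for any infinite family of exponents.

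\subsection{Our results}
Let $K$ be a number field with ring of integers $\calO_K$. We consider the equations
\begin{equation}\label{fermat}
a^N+b^N=c^N,\qquad a,b,c\in K,
\end{equation}
and, for an odd prime $\ell$,
\begin{equation}\label{ternary}
a^N+b^N=c^\ell,\qquad a,b,c\in\calO_K.
\end{equation}
A solution is \textbf{non-trivial} if $abc\neq0$. A solution of \eqref{ternary} is \textbf{primitive} if no prime of $K$ divides two of $a,b,c$.

\begin{theorem}\label{main1}
Let $K$ be a number field of degree $d$. Equation \eqref{fermat} has no non-trivial solution in either of the following cases.
\begin{itemize}
\item[Case I] $N$ is a power of $2$ and $N\geq16d$.
\item[Case II] $N$ is a power of $3$, $N\geq15d$, and $K$ has at most two primes above $3$.
\end{itemize}
\end{theorem}

Case I imposes no condition on $K$ other than the bound on its degree. For even $N\geq4$ the polynomial $x^N+(1-x)^N-1$ has degree $N$ and simple zeros at $0$ and $1$. Its remaining zeros give non-trivial points on $F_N$. We therefore obtain the exact order of magnitude of the least degree of such a point.

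\begin{cor}
Let $N\geq4$ be a power of $2$, and let $d(N)$ be the least degree of a number field in which \eqref{fermat} has a non-trivial solution. Then
\[
N/16<d(N)\leq N-2.
\]
\end{cor}

The theorem of Debarre and Klassen, together with Northcott's theorem, shows ineffectively that $d(2^n)\to\infty$. The content of the corollary is the linear rate. An effective form of Vojta's conjecture is quoted as a theorem in the recent preprint \cite[Theorem 2.2]{Cond}. We do not use it. For points of a fixed degree $d$, Vojta's conjecture gives the asymptotic FLT apart from solutions proportional to roots of unity. It does not say how the bound on the exponent grows with $d$, so it does not give Theorem \ref{main1}.

Recall that a prime $\ell$ is \emph{regular} if it does not divide the class number of $\Q(\zeta_\ell)$. In particular $2$ and $3$ are regular.

\begin{theorem}\label{main2}
Let $\ell$ be an odd regular prime, let $K$ be a number field of degree $d$, and let $N\geq5\ell d$ be a power of $\ell$. Assume one of the following:
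\begin{enumerate}[(i)]
\item $K$ contains $\zeta_\ell$ and has only one prime above $\ell$;
\item no completion of $K$ at a prime above $\ell$ contains $\zeta_\ell$.
\end{enumerate}
Then \eqref{ternary} has no non-trivial primitive solution in which $b$ is divisible by every prime of $K$ above $\ell$.
\end{theorem}

For $\ell=3$, part (i) has the same conclusion as \cite[Theorem 1.1]{IKO}. It needs neither the two conjectures nor the hypothesis on the class number, and its bound is $15[K:\Q]$. However, its exponents are powers of $3$. Both of our theorems extend at once to multiples of $N$, but they say nothing about large prime exponents.

Here is an outline of the proofs. The conjugates of a solution define a rational point $\Delta$ on the Jacobian $J$ of a quotient of $F_N$. Over $\Q_\ell$ they lie in small discs, where a divisor is described by a polynomial $f\equiv1\pmod\ell$. Taking a root of $f$ as a power series divides $\Delta$ by a power of $\ell$ in $J(\Q_\ell)$. Because $\ell$ is regular, the divided point is again rational, up to torsion. It must then satisfy a relation in a cyclotomic field, and we show that it does not. For $\ell=2$ a congruence keeps the conjugates away from the points of $F_N$ with $z=0$, and this is why Case I needs no hypothesis on $K$.

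Several of the ideas are borrowed. The cyclotomic relation and the use of logarithmic derivatives go back to Kummer. The closest earlier work is that of McCallum \cite{Mc}, who proved the second case of FLT over $\Q$ for regular primes by descent and Chabauty's method. Chabauty's method for points of higher degree was developed by Siksek \cite{Si}. The strategy of dividing a class locally and then testing it against a descent condition is that of Poonen and Stoll \cite{PSt} and Stoll \cite{St}. Anderson \cite{An} used invertible power series to construct points on Jacobians of Fermat quotients. What we add is a form of this strategy that is uniform along the tower of exponents $\ell^n$ and allows arbitrary ramification at $\ell$ in $K$.

\section{Preliminaries}

Throughout, $\ell$ is a regular prime and
\[
(q,C)=\begin{cases}(4,16)&\text{if }\ell=2,\\ (\ell,5\ell)&\text{if $\ell$ is odd.}\end{cases}
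\]
We fix an embedding $\overline\Q\subset\overline\Q_\ell$ and write $v$ for the valuation with $v(\ell)=1$. The letter $M$ denotes a power of $\ell$ with $M\geq C$, and $\zeta$ is a primitive $M$-th root of unity.

\subsection{Cyclotomic fields}
We begin with a standard argument of Iwasawa \cite{Iw}.

\begin{lemma}\label{totram}
Let $L/\Q$ be a finite Galois extension containing $\mu_q$ and unramified at every prime $p\neq\ell$. If $[L:\Q(\mu_q)]$ is a power of $\ell$, then $\ell$ is totally ramified in $L$. In particular, the class number of $\Q(\zeta)$ is prime to $\ell$.
\end{lemma}

\begin{proof}
The field $\Q(\mu_q)$ is totally complex, and $\ell$ is totally ramified in it. Suppose that an inertia group at $\ell$ is a proper subgroup of the $\ell$-group $\Gal(L/\Q(\mu_q))$. Then it lies in a normal subgroup of index $\ell$. The fixed field of that subgroup is an everywhere unramified cyclic extension of $\Q(\mu_q)$ of degree $\ell$, which does not exist. For the last assertion, take $L$ to be the Hilbert $\ell$-class field of $\Q(\zeta)$.
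\end{proof}

The next lemma is Kummer's relation, applied to a norm. Taking the norm is what removes the units and the class group of $K$ from the argument.

\begin{lemma}\label{kummer}
Let $K$ be a number field and $S$ a power of $\ell$. Suppose that $u,w\in K$ satisfy $1-u^M=w^S\neq0$, and put $F(T)=\Norm_{K/\Q}(1-uT)$. Then
\[
F(\zeta)/F(\zeta^{-1})=\pm\zeta^a\alpha^S
\]
for some $a\in\Z$ and some $\alpha\in\Q(\zeta)$ with $v(\alpha)=0$.
\end{lemma}

\begin{proof}
Let $c\in\Q^\times$ be the content of $F$. Let $\frakp$ be a prime of $\Q(\zeta)$ above $p\neq\ell$, with completion $E$ and normalized valuation $v_\frakp$. Write $K\otimes_\Q E=\prod_jE_j$ as a product of fields. Then $F(\zeta)=\prod_j\Norm_{E_j/E}(1-\zeta u)$.

If $u$ is not integral in $E_j$, the $j$-th factor has valuation $[E_j:E]v_\frakp(u)$. By Gauss's lemma these valuations add up to $v_\frakp(c)$. If $u$ is integral in $E_j$, then at most one of the elements $1-\eta u$ with $\eta\in\mu_M$ is a non-unit, and their product is $w^S$. Hence the $j$-th factor has valuation $0$ or $S\,v_\frakp(\Norm_{E_j/E}w)$.

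It follows that $S$ divides $v_\frakp(F(\zeta)/c)$ for all $\frakp\nmid\ell$. Since the class number is prime to $\ell$, we can write $F(\zeta)=c\,\varepsilon(1-\zeta)^b\beta^S$ with $\varepsilon$ a unit, $b\in\Z$ and $\beta\in\Q(\zeta)$. Divide this by its complex conjugate. The quotient $\varepsilon/\bar\varepsilon$ is a root of unity by Kronecker's theorem, so we may take $\alpha=\beta/\bar\beta$.
\end{proof}

Put $\calO=\Z_\ell[\zeta]$, $\pi=\zeta-1$ and $e=M(\ell-1)/\ell$. The different $\frakd$ of $\calO$ is generated by $\Phi_M'(\zeta)$, and
\[
v(\frakd)=v(M)-\frac1{\ell-1}.
\]
The rule $\partial(A(\zeta))=\zeta A'(\zeta)$, for $A\in\Z_\ell[T]$, defines a $\Z_\ell$-linear derivation $\partial:\calO\to\calO/\frakd$.

\begin{lemma}\label{nonpower}
Let $G\in T\Z_\ell[[T]]$ have coefficients tending to $0$. Suppose that its reduction $\overline G\in\F_\ell[T]$ has degree at most $M/C$ and non-zero derivative. Put $h=1+qG$. Then $h(\zeta)/h(\zeta^{-1})$ is not of the form $\pm\zeta^a\beta^q$ with $a\in\Z$ and $\beta\in\Q_\ell(\zeta)$.
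\end{lemma}

\begin{proof}
As $M\geq C$, we have $\ell\mid e$ and $v(\frakd)\geq v(q)+1/\ell$, and $-1$ is a $q$-th power in $\calO$. Write $h(\zeta)/h(\zeta^{-1})=1+q\gamma$, so that
\[
\gamma\equiv G(\zeta)-G(\zeta^{-1})\pmod{q\calO}.
\]
Suppose that $1+q\gamma=\zeta^a\beta^q$. Then $\beta$ is a unit. Applying $\partial$ and reducing modulo $q$ gives $q\mid a$, so we may assume that $a=0$.

Now $\prod_{\eta\in\mu_q}(\beta-\eta)=q\gamma$, so one factor has valuation at least $v(q)/q=1/\ell$. After multiplying $\beta$ by an element of $\mu_q$ we have $\beta\equiv1\pmod{\pi^{e/\ell}}$. Therefore $\pi^{e/\ell-1}$ divides $\partial\beta$. From $q\,\partial\gamma\equiv q\beta^{q-1}\partial\beta\pmod\frakd$ we conclude that $\pi^{e/\ell-1}$ divides $\partial\gamma$.

Since $\calO/\ell\calO=\F_\ell[T]/(T-1)^e$, this means that the Laurent polynomial
\[
T\,\overline G{}'(T)+T^{-1}\overline G{}'(T^{-1})
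\]
vanishes at $T=1$ to order at least $e/\ell-1$. It is non-zero, because the first summand involves only positive powers of $T$ and the second only negative powers. Its order of vanishing is thus at most $2\deg\overline G$. Hence
\[
M(\ell-1)/\ell^2=e/\ell\leq2\deg\overline G+1\leq3M/C.
\]
This is false for our choice of $C$.
\end{proof}

\subsection{The auxiliary curve and related facts}
Let $X=X_M$ be the smooth projective curve over $\Q$ with affine equation
\[
W^q=1-U^M,
\]
and let $J$ be its Jacobian. Put $O=(0,1)$, and $R_\xi=(\xi,0)$ for $\xi\in\mu_M$. Since $q\mid M$, the map $U:X\to\mathbb P^1$ is totally ramified at the points $R_\xi$ and unramified elsewhere. The following facts are well known; compare \cite{AI}.

\begin{lemma}\label{curve}
The classes $[R_\xi-O]$ are torsion, $J$ has good reduction away from $\ell$, and $\Gal(\overline\Q/\Q(\zeta))$ acts on $J[\ell]$ through an $\ell$-group.
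\end{lemma}

\begin{proof}
Let $D_\infty$ be the polar divisor of $U$. Then $\dv(U-\xi)=qR_\xi-D_\infty$ and $\dv(W-1)=MO-(M/q)D_\infty$, so $M[R_\xi-O]=0$. The curve $X$ is a quotient of $F_M$, which has good reduction away from $\ell$.

Let $\tau$ generate the cyclic covering group of $U$. It is defined over $\Q(\zeta)$, and $1-\tau$ is nilpotent on $J[\ell]$. So $J[\ell]$ has a filtration, stable under $\Gal(\overline\Q/\Q(\zeta))$, whose graded pieces embed in $J(\overline\Q)^\tau$. It suffices to show that every $\tau$-invariant class $[D]$ is defined over $\Q(\zeta)$. Write $\tau D-D=\dv(g)$. The norm of $g$ is constant, and we may scale it to be $1$. By Hilbert's Theorem 90, $D$ is then equivalent to a $\tau$-invariant divisor. Such a divisor is a combination of the points $R_\xi$ and of fibres of $U$, and each fibre is equivalent to $qR_1$.
\end{proof}

The binomial series for $(1-t)^{1/\ell^s}$ converges when $v(t)>s+1/(\ell-1)$. We therefore have the following open discs on $X$, defined over $\Q_\ell$ and $\Q_\ell(\xi)$ respectively:
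\begin{align*}
\iota_O(t)&=\bigl(t,(1-t^M)^{1/q}\bigr),& v(t)&>\rho_O:=\frac1M\Bigl(v(q)+\frac1{\ell-1}\Bigr),\\
\iota_\xi(t)&=\bigl(\xi(1-t^q)^{1/M},t\bigr),& v(t)&>\rho_R:=\frac1q\Bigl(v(M)+\frac1{\ell-1}\Bigr).
\end{align*}

Let $\Log:J(\overline\Q_\ell)\to\Lie(J)\otimes\overline\Q_\ell$ be the abelian logarithm. It is a Galois equivariant homomorphism whose kernel is the torsion subgroup. On an open disc in a curve, of good or bad reduction, the abelian integral of a regular differential is computed by termwise integration \cite[Section 3]{KRZ}. Thus, if $\iota$ is one of the discs above and $L$ is its field of definition, there are $\lambda_j\in\Lie(J)\otimes L$ such that $\sum_j\lambda_jt^{j-1}$ converges on the disc and
\begin{equation}\label{integral}
\Log[\iota(t)-\iota(0)]=\sum_{j\geq1}\lambda_j\frac{t^j}j.
\end{equation}

Summing \eqref{integral} over a divisor leads to power sums. We write $[T^j]$ for the coefficient of $T^j$. If $f=\prod_i(1-t_iT)$, then expanding $-\log f$ in two ways gives
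\begin{equation}\label{newton}
\frac1j\sum_it_i^j=\sum_{s\geq1}\frac1s\,[T^j](1-f)^s.
\end{equation}

\section{Properties of the Jacobian}

The main result of this section says that a short divisor in the disc around $O$ cannot be too close to a rational divisor class. The curve is chosen in terms of the divisor.

\begin{theorem}\label{key}
Let $N$ be a power of $\ell$, and let
\[
f=\prod_{i=1}^r(1-x_iT)=1+\ell^mg,\qquad x_i\in\overline\Q_\ell,\quad g=\sum_{j=1}^r g_jT^j\in\Z_\ell[T],
\]
where $r\leq N/C$ and $m\geq v(q)$. Suppose that $g_{j_0}$ is a unit. Put $k=v(j_0)$ and $M=N/\ell^k$. Then $M\geq C$, the class
\[
\Delta_f=\sum_{i=1}^r\bigl[\iota_O\bigl(x_i^{\ell^k}\bigr)-O\bigr]\in J(\Q_\ell)
\]
on $X_M$ is defined, and there is no $\Delta\in J(\Q)$ with
\[
\Log\Delta-\Log\Delta_f\in\ell^{m+k}\Log J(\Q_\ell).
\]
\end{theorem}

The proof is given in Section \ref{proofkey}, after its global and local ingredients.

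\subsection{Division of rational points}

\begin{lemma}\label{divide}
If $Q\in J(\Q_\ell)$ and $\ell^sQ\in J(\Q)$ for some $s\geq0$, then $Q\in J(\Q)$.
\end{lemma}

\begin{proof}
Let $L$ be the field generated by $\zeta$ and by all points $Q'$ with $\ell^sQ'=\ell^sQ$. It is a finite Galois extension of $\Q$, and it is unramified at every $p\neq\ell$ because $J$ has good reduction there. The group $\Gal(L/\Q(\zeta))$ embeds in $J[\ell^s]\rtimes\operatorname{Aut}J[\ell^s]$, and by Lemma \ref{curve} it is an $\ell$-group. By Lemma \ref{totram}, the decomposition group at $\ell$ is all of $\Gal(L/\Q)$. This group fixes $Q$.
\end{proof}

We now use the usual descent map for cyclic covers; see \cite{PSc}. The function $\phi=(1-\zeta U)/(1-\zeta^{-1}U)$ has divisor $q(R_{\zeta^{-1}}-R_\zeta)$. As $X$ has a rational point, every class in $J(\Q)$ or $J(\Q_\ell)$ is represented by a divisor $D$ over the same field. We can choose $D$ to avoid the points $R_\xi$ and the poles of $U$. By Weil reciprocity, $[D]\mapsto\phi(D)$ defines a homomorphism
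\[
\kappa:J(\Q_\ell)\longrightarrow\Q_\ell(\zeta)^\times\big/\bigl(\pm\zeta^{\Z}\cdot\Q_\ell(\zeta)^{\times q}\bigr).
\]
It is trivial on the open subgroup $qJ(\Q_\ell)$, so it is locally constant.

\begin{proposition}\label{global}
Let $Q\in J(\Q_\ell)$. If $\ell^s\Log Q=\Log\Delta$ for some $s\geq0$ and some $\Delta\in J(\Q)$, then $\kappa(Q)=1$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{kummer}, with $S=q$, to each closed point in the support of a rational divisor. This shows that $\kappa$ is trivial on $J(\Q)$. The point $\ell^sQ-\Delta$ is torsion. Let $t$ be the part of its order that is prime to $\ell$. By Lemma \ref{divide} we have $tQ\in J(\Q)$. Hence $\kappa(Q)^t=\kappa(Q)^q=1$, and so $\kappa(Q)=1$.
\end{proof}

\subsection{Division on a disc}

\begin{proposition}\label{disc}
Let $\iota$ be one of the discs $\iota_O,\iota_\xi$, defined over $L$ and with domain $v(t)>\rho$. Let $\lambda_j$ be as in \eqref{integral}. Suppose that $b=\sum_{j\geq1}b_jT^j\in L[[T]]$ satisfies
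\[
v(b_j)\geq\frac1{\ell-1}+j\sigma\qquad(j\geq1)
\]
for some $\sigma>\rho$. Then there is a point $Q\in J(L)$ with $\Log Q=\sum_j\lambda_jb_j$. If $\iota=\iota_O$, we can choose $Q$ so that $\kappa(Q)$ is the class of $h(\zeta)/h(\zeta^{-1})$, where $h=\exp(-b)$.
\end{proposition}

\begin{proof}
Choose a rational number $\sigma'$ with $\rho<\sigma'<\sigma$. We work in the Banach algebra of series $\sum a_jT^j$ over $L$ with $v(a_j)-j\sigma'\to\infty$, with the valuation $v'=\min_j(v(a_j)-j\sigma')$. The series $b$ belongs to it and $v'(b)>1/(\ell-1)$. Hence $h$ belongs to it, and $v'(h-1)>0$.

Let $h_n$ be the truncation of $h$ in degree $n$, and write $h_n=\prod_i(1-t_{n,i}T)$. Since $v'(h_n-1)>0$, each $t_{n,i}$ has valuation greater than $\sigma'$. So we can define
\[
Q_n=\sum_i[\iota(t_{n,i})-\iota(0)]\in J(L).
\]
By \eqref{integral}, $\Log Q_n=\sum_j\lambda_j[T^j](-\log h_n)$. The valuations of the coordinates of $\lambda_j$ are at least $-j\sigma'-O(1)$, because $\sum\lambda_jt^{j-1}$ converges when $v(t)=\sigma'$. Moreover $-\log h_n\to b$ with respect to $v'$. Therefore $\Log Q_n\to\sum_j\lambda_jb_j$.

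The group $J(L)$ is compact, and we take for $Q$ the limit of a subsequence of the $Q_n$. If $\iota=\iota_O$, then $\phi(O)=1$, so $\kappa(Q_n)$ is the class of $h_n(\zeta)/h_n(\zeta^{-1})$. These elements converge to $h(\zeta)/h(\zeta^{-1})$. The last assertion follows, since $\kappa$ is locally constant and $\Q_\ell(\zeta)^{\times q}$ is open.
\end{proof}

\subsection{Proof of Theorem \ref{key}}\label{proofkey}
We have $\ell^k\leq j_0\leq r\leq N/C$, so $M\geq C$. The $x_i$ are the roots of a monic polynomial congruent to $T^r$ modulo $\ell$, so $v(x_i)\geq1/r$. Hence
\[
v\bigl(x_i^{\ell^k}\bigr)\geq C/M>3/M\geq\rho_O,
\]
and $\Delta_f$ is defined. Put
\begin{equation}\label{bj}
b_j=\frac q{\ell^{m+k}}\cdot\frac1j\sum_ix_i^{\ell^kj}
=\frac q{\ell^m}\sum_{s\geq1}\frac1s\,[T^{\ell^kj}](-\ell^mg)^s,
\end{equation}
where the second equality is \eqref{newton}. By \eqref{integral},
\[
\Log\Delta_f=\frac{\ell^{m+k}}q\sum_j\lambda_jb_j.
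\]

The $s$-th term on the right of \eqref{bj} vanishes unless $s\geq\ell^kj/r\geq Cj/M$. Its valuation is at least
\[
v(q)+m(s-1)-v(s)\geq s\,v(q)-v(s)\geq\frac1{\ell-1}+\frac s2.
\]
Here we used $v(s)\leq(s-1)/(\ell-1)$. So Proposition \ref{disc} applies with $\sigma=C/(2M)>\rho_O$. It gives $Q\in J(\Q_\ell)$ such that $\Log\Delta_f=(\ell^{m+k}/q)\Log Q$ and $\kappa(Q)$ is the class of $h(\zeta)/h(\zeta^{-1})$, with $h=\exp(-\sum b_jT^j)$.

For $s\geq2$ we have $v(q^s/s)\geq v(q^s/s!)\geq v(q)+1$. Modulo $q\ell$, therefore, only the linear terms of \eqref{bj} and of the exponential series contribute to $h-1$. Thus $h=1+qG$ with
\[
G\equiv\sum_{j\geq1}g_{\ell^kj}T^j\pmod\ell.
\]
The polynomial $\overline G$ has degree at most $r/\ell^k\leq M/C$. It has a non-zero term in degree $j_0/\ell^k$, which is prime to $\ell$, so its derivative is non-zero. By Lemma \ref{nonpower}, $\kappa(Q)\neq1$.

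Suppose now that $\Log\Delta-\Log\Delta_f=\ell^{m+k}\Log Q'$ with $\Delta\in J(\Q)$ and $Q'\in J(\Q_\ell)$. Then
\[
\Log\Delta=\frac{\ell^{m+k}}q\Log(Q+qQ').
\]
Proposition \ref{global} gives $\kappa(Q)=\kappa(Q+qQ')=1$, a contradiction.\qed

\section{Proof of Theorem \ref{main1}}

We first locate the solutions $\ell$-adically. If $S$ is a power of $\ell$, the binomial theorem gives
\begin{equation}\label{near1}
v(t-1)>1/S\quad\Longrightarrow\quad v(t^S-1)>1.
\end{equation}

\begin{lemma}\label{local}
Let $\ell\in\{2,3\}$, let $N$ be a power of $\ell$, and let $L/\Q_\ell$ have degree less than $N$. Suppose that $x,y\in L$ satisfy $x^N+y^N=1$. Then $x$ and $y$ are not both units. If $\ell=2$, both are integral.
\end{lemma}

\begin{proof}
Every positive value of $v$ on $L$ exceeds $1/N$. If $t\in L$ and $v(t^N-1)>0$, then $v(t-1)>0$. By \eqref{near1}, no $t\in L$ has $v(t^N-1)=1$.

Suppose that $x$ and $y$ are units, and put $t=x+y$. Then $t^N-1=\sum_{0<i<N}\binom Nix^iy^{N-i}$, and $\binom Ni$ has valuation $v(N)-v(i)$. Modulo $\ell^2$ the sum is
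\[
\binom N{N/2}(xy)^{N/2}\quad\text{if }\ell=2,\qquad
\binom N{N/3}(xy)^{N/3}\bigl(x^{N/3}+y^{N/3}\bigr)\quad\text{if }\ell=3.
\]
The last factor is a unit, since its cube is $1$ modulo $3$. In both cases $v(t^N-1)=1$, which is impossible.

If $\ell=2$ and $v(x)<0$, then $(y/x)^N-1=x^{-N}-2$ has valuation $1$. This is also impossible, and the same argument applies to $y$.
\end{proof}

Theorem \ref{main1} will follow from the next result, which holds for every regular prime $\ell$.

\begin{theorem}\label{twocusps}
Let $K$ be a number field of degree $d$ and let $N=\ell^n\geq Cd$. There are no $x,y\in K^\times$ with $x^N+y^N=1$ such that, at every prime of $K$ above $\ell$, one of $x,y$ has positive valuation.
\end{theorem}

\begin{proof}
Suppose that such $x,y$ exist. Let $(x_i,y_i)$, for $1\leq i\leq d$, be their images under the embeddings of $K$ in $\overline\Q_\ell$. The indices are partitioned into the sets
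\[
I_x=\{i:v(x_i)>0\},\qquad I_y=\{i:v(y_i)>0\},
\]
both stable under $\Gal(\overline\Q_\ell/\Q_\ell)$. We have $v(y_i-1)\geq1/d$ for $i\in I_x$, and $v(x_i-1)\geq1/d$ for $i\in I_y$. Consider the polynomials
\[
f=\prod_{i\in I_x}(1-x_iT),\qquad f_y=\prod_{i\in I_y}(1-y_iT).
\]
They lie in $1+\ell T\Z_\ell[T]$, and they are not both equal to $1$, since $xy\neq0$. Let $m\geq1$ be the largest integer with $f\equiv f_y\equiv1\pmod{\ell^m}$. After interchanging $x$ and $y$ if necessary, $f=1+\ell^mg$ where some coefficient $g_{j_0}$ of $g$ is a unit. Put $k=v(j_0)$ and $M=N/\ell^k$. Since $\ell^k\leq d$, we have $M\geq C$. The congruence for $f_y$ gives
\begin{equation}\label{ysmall}
v(y_i)\geq m/d\geq Cm/N\qquad(i\in I_y).
\end{equation}

\emph{Step 1: we have $m\geq v(M)-1$.} In this step only, we use a primitive $N$-th root of unity $\zeta_N$, and the derivation $\partial$ of $\Z_\ell[\zeta_N]$. The different of this ring is divisible by $\ell^{n-1}$. Put
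\[
F=\prod_{i=1}^d(1-x_iT)\in\Z_\ell[T],\qquad \widetilde F(T)=F(1/T),\qquad\vartheta=T\frac{d}{dT}.
\]
By Lemma \ref{kummer}, $F(\zeta_N)=\pm\zeta_N^a\alpha^N\widetilde F(\zeta_N)$ with $v(\alpha)=0$. Apply $\partial$ and multiply by $\widetilde F(\zeta_N)$. We find that
\[
H=\widetilde F\,\vartheta F-F\,\vartheta\widetilde F-aF\widetilde F
\]
satisfies $H(\zeta_N)\equiv0\pmod{\ell^{n-1}}$. The exponents in $H$ lie between $-d$ and $d$. As $2d<N(\ell-1)/\ell$, the corresponding powers of $\zeta_N$ are part of a $\Z_\ell$-basis of $\Z_\ell[\zeta_N]$. Hence $H\equiv0\pmod{\ell^{n-1}}$.

Let $\Lambda=\Z/\ell^{n-1}\Z$, and write $F=fF_1$ with $F_1=\prod_{i\in I_y}(1-x_iT)$. The polynomial $f$ is a unit in $\Lambda[T]$, and $\widetilde F$ is a unit in $\Lambda[[1/T]]$. The leading coefficient of $F_1$ is a unit, so $F_1$ is a power of $T$ times a unit of $\Lambda[[1/T]]$. Dividing $H$ by $F\widetilde F$ in $\Lambda((1/T))$ gives
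\[
\frac{\vartheta f}f=a+\frac{\vartheta\widetilde F}{\widetilde F}-\frac{\vartheta F_1}{F_1}.
\]
The left side lies in $T\Lambda[T]$ and the right side in $\Lambda[[1/T]]$, so both are zero. Thus $\vartheta f\equiv0\pmod{\ell^{n-1}}$. The coefficient of $T^{j_0}$ gives $m+k\geq n-1$, which is the claim.

In particular $m\geq3$ if $\ell=2$, and $m\geq2$ if $\ell=3$. So $f$ satisfies the hypotheses of Theorem \ref{key}. Put $\nu=m+1+1/(\ell-1)$. Then
\begin{equation}\label{ineq}
\rho_R\leq\nu/q\qquad\text{and}\qquad2Cm>3(q+1)\nu.
\end{equation}
The first inequality is Step 1. The second reads $32m>15m+30$ for $\ell=2$ and $30m>12m+18$ for $\ell=3$. For $\ell\geq5$ it follows from $q+1\leq6\ell/5$ and $\nu\leq9m/4$.

\emph{Step 2: the rational class.} Put $w_i=y_i^{N/q}$. The points $P_i=(x_i^{\ell^k},w_i)$ lie on $X_M$, and
\[
\Delta=\sum_{i=1}^d[P_i-O]\in J(\Q).
\]
Let $i\in I_x$. Since $1/d>q/N$, we have $v(w_i-1)>1$ by \eqref{near1}. Since $v(x_i^N)\geq C$, the value of the binomial series $(1-x_i^N)^{1/q}$ also differs from $1$ by an element of valuation greater than $1$. The quotient of these two $q$-th roots of $1-x_i^N$ is a root of unity $\eta$ with $v(\eta-1)>1$, so $\eta=1$. Therefore $P_i=\iota_O(x_i^{\ell^k})$, and
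\[
\Delta-\Delta_f=\sum_{i\in I_y}[P_i-O].
\]

\emph{Step 3: the remaining points give a highly divisible class.} For $i\in I_y$, \eqref{ysmall} and \eqref{ineq} give $v(w_i)\geq Cm/q>\rho_R$. So $P_i=\iota_{\xi_i}(w_i)$ for a unique $\xi_i\in\mu_M$, and the map $i\mapsto\xi_i$ commutes with $\Gal(\overline\Q_\ell/\Q_\ell)$. Fix $\xi\in\mu_M$ and put
\[
I_\xi=\{i\in I_y:\xi_i=\xi\},\qquad f_\xi=\prod_{i\in I_\xi}(1-y_iT),\qquad
\Delta_\xi=\sum_{i\in I_\xi}[P_i-R_\xi].
\]
Both $f_\xi$ and $\Delta_\xi$ are defined over $L=\Q_\ell(\xi)$. The coefficients of $1-f_\xi$ have positive valuation, hence valuation at least $1/e$, where $e=M(\ell-1)/\ell$.

Let $j\geq1$ and $A=Cmj/q$. The coefficient of $T^{jN/q}$ in $(1-f_\xi)^s$ is an integral homogeneous polynomial of degree $jN/q$ in the $y_i$. By \eqref{ysmall} and the previous paragraph, its valuation is at least $\max(s/e,A)$. We have $A\geq12$ if $\ell=2$, and $A\geq5$ otherwise. In this range $\log_\ell A\leq A/3$, and $t-\log_\ell t$ is increasing for $t\geq A$, where $\log_\ell$ is the real logarithm to base $\ell$. Therefore, for all $s\geq1$,
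\[
\max(s/e,A)-v(s)\geq A-\log_\ell A-\log_\ell e\geq\tfrac23A-\log_\ell e.
\]
Also $v(N/q)-\log_\ell e\geq k-1$. Applying \eqref{newton} with the exponent $jN/q$, we obtain
\[
v\Bigl(\frac1j\sum_{i\in I_\xi}w_i^j\Bigr)\geq k-1+\frac{2Cm}{3q}\,j.
\]
So the elements $b_j=\ell^{-m-k}j^{-1}\sum_{i\in I_\xi}w_i^j$ of $L$ satisfy
\[
v(b_j)\geq\frac{2Cm}{3q}\,j-m-1\geq\frac1{\ell-1}+j\sigma,\qquad\text{where }\sigma=\frac{2Cm}{3q}-\nu.
\]
By \eqref{ineq} we have $\sigma>\rho_R$. Proposition \ref{disc} and \eqref{integral} now give
\[
\Log\Delta_\xi\in\ell^{m+k}\Log J(L).
\]

Take the trace from $L$ to $\Q_\ell$, and sum over a set of representatives for the Galois orbits in $\mu_M$. As the classes $[R_\xi-O]$ are torsion, we get
\[
\Log\Delta-\Log\Delta_f=\sum_{\xi\in\mu_M}\Log\Delta_\xi\in\ell^{m+k}\Log J(\Q_\ell).
\]
This contradicts Theorem \ref{key}.
\end{proof}

Now let $(a,b,c)$ be a non-trivial solution of \eqref{fermat}.

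\subsection{Case I}
Take $\ell=2$, $x=a/c$ and $y=b/c$. By Lemma \ref{local}, one of $x,y$ has positive valuation at each prime of $K$ above $2$. This contradicts Theorem \ref{twocusps}.

\subsection{Case II}
Take $\ell=3$. After changing the sign of $c$, the equation becomes $a^N+b^N+c^N=0$. At each prime above $3$, the least of the valuations of $a,b,c$ is attained at least twice. By Lemma \ref{local} it is not attained three times, so exactly one coordinate has larger valuation than the other two. There are at most two such primes. After a permutation we may therefore assume that this coordinate is never $c$. Then $x=-a/c$ and $y=-b/c$ contradict Theorem \ref{twocusps}. This completes the proof of Theorem \ref{main1}.\qed

\section{Proof of Theorem \ref{main2}}

Let $(a,b,c)$ be a non-trivial primitive solution of \eqref{ternary} with $b$ divisible by every prime above $\ell$. Put $x=-b/a$ and $w=c/a^{N/\ell}$, so that $w^\ell=1-x^N$. At each prime $\lambda\mid\ell$ we have $v(x)\geq1/d$, and so $v(x^N)\geq5\ell$. The binomial series converges in $K_\lambda$, and
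\[
w=\eta_\lambda(1-x^N)^{1/\ell}
\]
for an $\ell$-th root of unity $\eta_\lambda\in K_\lambda$. In case (ii), every $\eta_\lambda$ equals $1$. In case (i), there is only one $\lambda$ and $\eta_\lambda\in K$, so we can make $\eta_\lambda=1$ by replacing $c$ with $c/\eta_\lambda$.

Let $(x_i,w_i)$ be the images of $(x,w)$ under the $d$ embeddings of $K$ in $\overline\Q_\ell$. Since $x\neq0$, we can write $f=\prod_i(1-x_iT)=1+\ell^mg$, where $m\geq1$ and some coefficient $g_{j_0}$ of $g\in\Z_\ell[T]$ is a unit. Define $k$ and $M$ as in Theorem \ref{key}. Then $\iota_O(x_i^{\ell^k})=(x_i^{\ell^k},w_i)$ for every $i$. These are the conjugates of a point of $X_M(K)$, so $\Delta_f\in J(\Q)$. Taking $\Delta=\Delta_f$ contradicts Theorem \ref{key}.\qed

\subsection{Numerical examples}
Section 4.1 of \cite{IKO} lists fields of degrees $4$ to $12$ which contain $\zeta_3$ and have one prime above $3$. Both cases of Theorem \ref{main1} apply to each of them, and so does Theorem \ref{main2} with $\ell=3$. The least exponents covered are as follows.

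\begin{center}
\begin{tabular}{|l|c|c|c|c|c|}
\hline
$[K:\Q]$&$4$&$6$&$8$&$10$&$12$\\
\hline\hline
$N=2^n$&$64$&$128$&$128$&$256$&$256$\\
$N=3^n$&$81$&$243$&$243$&$243$&$243$\\
\hline
\end{tabular}
\end{center}

\begin{remark}
Some hypothesis on $K$ is necessary in Theorem \ref{main2}. For every $N$, the triple $(1,\ell,(1+\ell^N)^{1/\ell})$ is a primitive solution over a field of degree at most $\ell$.

We do not know how to remove the hypothesis on the primes above $3$ in Case II of Theorem \ref{main1}. With three such primes, the conjugates of a solution can lie near both $U=0$ and $U=\infty$. Their contributions to $\kappa$ can then cancel.
\end{remark}

\end{document}
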